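\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\Eeq}{E_{\rm eq}}
\newcommand{\Ess}{E_{\rm ss}}
\newcommand{\Keq}{K_{\rm eq}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Fluctuations in boundary driven harmonic crystals]{Long-range correlations and Gaussian fluctuations in boundary driven harmonic crystals with velocity flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K35, 82C05, 82C31, 60K37}
\keywords{Stationary nonequilibrium states, energy fluctuations, Fourier's law, velocity flips, disordered harmonic crystal}

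\begin{abstract}
We prove a central limit theorem, with long-range covariance, for the energy in the steady state of a pinned harmonic crystal with velocity flips between two thermostats. The dimension is arbitrary, and the masses and the pinning may be random. We also obtain Fourier's law and the nonequilibrium fluctuations.
\end{abstract}

\maketitle

\section{Introduction}

A conductor held between two thermostats reaches a steady state which is locally Gibbsian, but in which macroscopically distant regions are expected to remain correlated. Spohn \cite{S} computed these correlations for the symmetric exclusion process, and Landim, Milan\'es and Olla \cite{LMO} proved the corresponding central limit theorem. Similar theorems are now known for other purely stochastic dynamics, see \cite{FGN,DC,RT}.

Among systems with a Hamiltonian bulk dynamics, a basic example of a normal conductor is the harmonic crystal whose velocities are reversed at random times. Bernardin, Kannan, Lebowitz and Lukkarinen \cite{BKLL} predicted the long-range energy correlations of its steady state from fluctuating hydrodynamics. To our knowledge this prediction has remained unproved, even for the homogeneous chain. We prove it for pinned crystals, in every dimension and with quenched disorder. In the disordered case Fourier's law itself, studied numerically in \cite{DVL}, seems to have been open, and we prove it as well.

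The oscillators occupy a cube of side $N$. They are coupled to their neighbors and to their rest positions by linear springs. Each velocity changes sign at rate $\gamma$, and two opposite faces are in contact with Langevin thermostats at temperatures $T_L$ and $T_R$. If $e_x$ is the energy at $x$, the fluctuation field is
\[
Y^N(u)=N^{-d/2}\sum_x\delta(u-x/N)\,\{e_x-E[e_x]\}\;.
\]
We show that in the steady state $Y^N$ converges to the centered Gaussian field with covariance
\begin{equation}\label{i1}
\bar T(u)^2\,\delta(u-v)+(T_R-T_L)^2\,(-\Delta)^{-1}(u,v)\;,
\end{equation}
where $\bar T(u)=T_L+(T_R-T_L)u_1$. This is also the covariance of the Kipnis--Marchioro--Presutti model \cite{BGL}. It depends neither on $\gamma$ nor on the disorder.

The plan of the proof is taken from \cite{LMO}. One first bounds the two point correlations of the conserved quantity, uniformly in time, using that they obey a closed linear equation driven by the squared gradient of the profile on the diagonal. This bound yields the convergence of the time dependent field, here to the solution of
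\begin{equation}\label{i2}
\partial_tY=\kappa\Delta Y+\nabla\cdot\big(\sqrt{2\kappa}\,T(t,u)\,\dot W\big)\;,
\end{equation}
where $\dot W$ is white noise and $T$ solves the heat equation. The steady state is then identified by letting $t\to\infty$.

For oscillators the correlation equation involves fourth moments, and it is not the equation of a random walk. Thus the maximum principle and the explicit Green function of \cite{LMO} are not available. We replace them by a matrix inequality for the covariance conditioned on the flips, and by a dissipation identity for quadratic forms. The correlation equation then also gives local equilibrium, which is needed to identify the noise in \eqref{i2}.

Several ingredients come from earlier work. The representation of the state as a mixture of Gaussians appears in \cite{BKLL,Si}. The second moments are those of the crystal with self-consistent reservoirs \cite{DVL}, for which Fourier's law was proved without disorder in \cite{BLL}. The closed equation for the kinetic temperatures is from \cite{BLL,Lu}, and virial identities are used in \cite{KLO}. The ergodic argument of Section \ref{sec5} is in the spirit of \cite{FFL}.

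\section{Notation and results}\label{sec2}

Fix $d\ge1$ and $\gamma,\lambda,T_L,T_R>0$. For $N\ge2$, let $\Lambda_N=\{1,\dots,N\}^d$. Set $\lambda_x=\lambda$ if $x_1\in\{1,N\}$ and $\lambda_x=0$ otherwise. Set $T_x=T_L$ if $x_1=1$ and $T_x=T_R$ if $x_1=N$.

The environment $\omega=(m_x,\nu_x)_{x\in\bb Z^d}$ of masses and pinning constants is an i.i.d.\ family with values in a compact subset of $(0,\infty)^2$. It may be constant. We denote its expectation by $\mathbf E$ and its shifts by $\tau_x$. The constants $c,C>0$ below do not depend on $N$.

We use mass-weighted coordinates $z=(q,p)$, so that the displacement at $x$ is $q_x/\sqrt{m_x}$ and the momentum is $\sqrt{m_x}\,p_x$. The energies are
\[
e_x=\frac{p_x^2}2+\frac{\nu_xq_x^2}{2m_x}+\frac14\sum_{y\in\Lambda_N,\,y\sim x}\Big(\frac{q_x}{\sqrt{m_x}}-\frac{q_y}{\sqrt{m_y}}\Big)^2,\qquad
H=\sum_xe_x=\frac{|p|^2+q\cdot\Phi q}2\;.
\]
The symmetric matrix $\Phi$ has range one and satisfies $c\le\Phi\le C$. For neighbors, $|\Phi_{xy}|\ge c$. Let $\sigma_x$ be the substitution $p_x\mapsto-p_x$, and let $\delta_x=\sigma_x-1$. The process $z(t)$ has generator
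\[
L_N=A+\gamma\sum_x\delta_x+\sum_x\lambda_x\big(T_x\partial_{p_x}^2-p_x\partial_{p_x}\big)\;,
\]
where $A=\sum_xA_x$ and $A_x=p_x\partial_{q_x}-(\Phi q)_x\partial_{p_x}$. It has a unique stationary measure (Proposition \ref{corr}), whose expectation is denoted by $\Ess$. The environment is always kept fixed.

\medskip\noindent{\bf Static picture.} The mean power supplied by the left thermostat is $J_N=\lambda\sum_{x:x_1=1}(T_L-\Ess[p_x^2])$.

\begin{theorem}\label{fourier}
There is a deterministic $\kappa\in(0,\infty)$, given by \eqref{kappa} and independent of $\lambda,T_L,T_R$, such that for almost every $\omega$
\[
N^{2-d}J_N\to\kappa(T_L-T_R)\;,\qquad N^{-d}\sum_x\big|\Ess[p_x^2]-\bar T(x/N)\big|^2\to0\;.
\]
\end{theorem}

Let $\Delta$ be the Laplacian on $[0,1]^d$, with Dirichlet conditions on the faces $u_1\in\{0,1\}$ and Neumann conditions on the others. Its normalized eigenfunctions $\varphi_n$ are multiples of $\sin(\pi n_1u_1)\prod_{i\ge2}\cos(\pi n_iu_i)$, and $-\Delta\varphi_n=\rho_n\varphi_n$ with $\rho_n=\pi^2|n|^2$. Let $\mc S$ be their linear span, let $S_t=e^{t\kappa\Delta}$, and let $\mc H_{-k}$ be the Hilbert space with squared norm $\sum_n\rho_n^{-k}Y(\varphi_n)^2$.

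Denote by $E_t$ the expectation at time $tN^2$. For continuous $G$, define
\[
Y^N_t(G)=N^{-d/2}\sum_xG(x/N)\big\{e_x(z(tN^2))-E_t[e_x]\big\}\;,
\]
and set
\begin{equation}\label{cov}
\mc C(G,G')=\int\bar T^2GG'\,du+(T_R-T_L)^2\int G\,(-\Delta)^{-1}G'\,du\;.
\end{equation}

\begin{theorem}\label{main}
Fix $k>d/2$ and start from the stationary measure. For almost every $\omega$, the field $Y_0^N$ converges in law in $\mc H_{-k}$ to the centered Gaussian field with covariance $\mc C$. For all continuous $G,G'$,
\[
\lim_{N\to\infty}\Ess\big[Y^N_0(G)Y^N_0(G')\big]=\mc C(G,G')\;.
\]
The finite dimensional distributions of $(Y^N_t)_{t\ge0}$ converge to those of the stationary centered Gaussian process with $E[Y_t(G)Y_s(G')]=\mc C(S_{t-s}G,G')$ for $s\le t$.
\end{theorem}

This is deduced in Section \ref{sec3} from Theorem \ref{noneq}.

\begin{remark}\rm
Taking $G=G'=1$ gives $N^{-d}\Var(H)\to T_LT_R+\frac5{12}(T_L-T_R)^2$. Local equilibrium alone would give $\frac13$ in place of $\frac5{12}$.
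\end{remark}

\begin{remark}\rm
The proof uses the pinning, through \eqref{decay}, and the linearity of the forces. Unpinned and anharmonic crystals are not covered.
\end{remark}

\section{Nonequilibrium fluctuations}\label{sec3}

We begin with some notation for quadratic forms. Let $\Eeq$ be the expectation under the Gibbs measure proportional to $e^{-H}$, and let $\Keq$ be its covariance matrix. On the space $\mc Q_N$ of homogeneous quadratic polynomials in $z$, consider the scalar product $(F,F')=\Cov_{\rm eq}(F,F')$. The norm $\|F\|$ is comparable, uniformly in $N$, to the $\ell^2$ norm of the coefficients. By Wick's formula,
\[
(F,p_x^2)=\partial_{p_x}^2F\;,\qquad (F,H)=\Eeq[F]\;.
\]
For $F\in\mc Q_N$ we have
\[
L_NF=\mc LF+\sum_x\lambda_xT_x(F,p_x^2)\;,\qquad \mc L=B+\gamma\sum_x\delta_x\;,\qquad B=A-\sum_x\lambda_xp_x\partial_{p_x}\;.
\]
These operators are bounded on $\mc Q_N$ uniformly in $N$. The operator $A$ is antisymmetric, $B-A$ is symmetric and nonpositive, and $\sigma_x$ is an orthogonal involution. The Dirichlet form and the carr\'e du champ are
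\begin{align*}
\mc D(F)&=-(F,\mc LF)=\frac\gamma2\sum_x\|\delta_xF\|^2+\sum_x\lambda_x\Eeq[(\partial_{p_x}F)^2]\;,\\
\Gamma(F)&=\gamma\sum_x(\delta_xF)^2+2\sum_x\lambda_xT_x(\partial_{p_x}F)^2\;.
\end{align*}

A family $(F_x)_{x\in\Lambda_N}$ in $\mc Q_N$ is called \emph{localized} if the coefficients of $F_x$ attached to sites $y,y'$ are bounded by $Ce^{-c|x-y|-c|x-y'|}$. For $u:\Lambda_N\to\bb R$, write
\[
F[u]=\sum_xu_xF_x\;,\qquad |u|^2=\sum_xu_x^2\;,\qquad|\nabla u|^2=\sum_{x\sim y}(u_x-u_y)^2\;.
\]
A function $G$ on $[0,1]^d$ is identified with $x\mapsto G(x/N)$. Joining sites by lattice paths gives
\begin{equation}\label{paths}
\sum_{x,y}e^{-c|x-y|}(u_x-u_y)^2\le C|\nabla u|^2\;.
\end{equation}
For a localized family, the coefficients of $F[u]$ attached to $y,y'$ are bounded by $Ce^{-c|y-y'|}\sum_xe^{-c|x-y|}|u_x|$. If $\sum_xF_x=0$, we may replace $u_x$ by $u_x-u_y$ in this bound. Hence
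\begin{equation}\label{loc}
\|F[u]\|\le C|u|\;,\qquad\text{and}\qquad\|F[u]\|\le C|\nabla u|\quad\text{if }\sum_xF_x=0\;.
\end{equation}
The entries of $\Phi^{-1}$ decay exponentially, by the Neumann series. So two localized families satisfy $|(F_x,F'_y)|\le Ce^{-c|x-y|}$.

We next describe the initial states. Let $\<\cdot\>_K$ be the expectation under the centered Gaussian measure with covariance $K$. Fix $T^*\ge\max(T_L,T_R)$. A measure is \emph{admissible} if it is a mixture of centered Gaussian measures whose random covariance $K$ satisfies
\begin{equation}\label{adm}
K\le T^*\Keq\;,\qquad \Var\<F\>_K\le (T^*)^2\|F\|^2\quad\text{for all }F\in\mc Q_N\;.
\end{equation}
For instance, the local Gibbs measure proportional to $\exp\{-\sum_xe_x/T_0(x/N)\}$ is admissible if $0<T_0\le T^*$.

Given the initial covariance $K_0$ and the flip clocks, $z(tN^2)$ is centered Gaussian. We denote its covariance by $K_t$. The following a priori bound is proved in Section \ref{sec5}.

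\begin{proposition}\label{corr}
The process has a unique stationary measure, and it is admissible. If $K_0$ satisfies \eqref{adm}, so does $K_t$ for all $t\ge0$. Moreover, for $F\in\mc Q_N$,
\[
E_t\big[(F-E_t[F])^2\big]\le2(T^*)^2\|F\|^2,\qquad E_t[\Gamma(F)]\le C\mc D(F)\;,\qquad|E_t[F]|\le CN^{d/2}\|F\|\;.
\]
\end{proposition}

From now on $\omega$ belongs to the set of full measure on which the ergodic theorems used in Section \ref{sec4} hold. That section provides the following corrected test functions.

\begin{proposition}\label{test}
There are linear maps $R_N:\mc S\to\mc Q_N$ with the following properties, for each $\varphi\in\mc S$.
\begin{enumerate}
\item[(a)] $\|R_N\varphi-N^{-d/2}e[\varphi]\|\to0$ and $\|N^2\mc LR_N\varphi-\kappa R_N\Delta\varphi\|\to0$.
\item[(b)] For every $\varepsilon>0$ there are $R'_N\in\mc Q_N$ such that the family $(N^{1+d/2}\delta_xR'_N)_x$ is localized,
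\[
\limsup_{N\to\infty}N^2\mc D(R_N\varphi-R'_N)\le\varepsilon\;,\qquad N^2\sum_x\lambda_x\Eeq[(\partial_{p_x}R'_N)^2]\to0\;.
\]
\item[(c)] For continuous $h$, $\ \frac\gamma2N^2\sum_xh(x/N)\|\delta_xR_N\varphi\|^2\to\kappa\int h|\nabla\varphi|^2du$.
\end{enumerate}
\end{proposition}

A sequence of admissible initial measures \emph{has profile} $T_0\in L^\infty$ if $N^{-d}E_0[e[G]]\to\int GT_0\,du$ for all continuous $G$. In that case we set $T(t)=\bar T+S_t(T_0-\bar T)$. The next statement is proved in Sections \ref{sec4} and \ref{sec5}.

\begin{proposition}\label{le}
The stationary measures have profile $\bar T$. For admissible initial measures with profile $T_0$, and every $t>0$, the following hold.
\begin{enumerate}
\item[(a)] $N^{-d}E_t[e[G]]\to\int G\,T(t)\,du$ for every continuous $G$.
\item[(b)] For every localized family,
\[
\int_0^tE_s\Big|N^{-d}\sum_x\big\{F_x^2-T(s,x/N)^2\Eeq[F_x^2]\big\}\Big|\,ds\to0\;.
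\]
\end{enumerate}
\end{proposition}

\begin{theorem}\label{noneq}
Consider admissible initial measures with profile $T_0$, and fix $k>d/2$. Then $N^{-d}e[G](z(tN^2))\to\int G\,T(t)\,du$ in $L^2$ for every continuous $G$.

If $Y^N_0$ converges in law in $\mc H_{-k}$ to $Y_0$, the finite dimensional distributions of $(Y^N_t)$ converge to those of
\begin{equation}\label{ou}
Y_t(G)=Y_0(S_tG)+W_t(G)\;.
\end{equation}
Here $W$ is a centered Gaussian process independent of $Y_0$, and for $s\le t$
\[
E[W_t(G)W_s(G')]=2\kappa\int_0^sdr\int T(r,u)^2\,\nabla S_{t-r}G\cdot\nabla S_{s-r}G'\,du\;.
\]
\end{theorem}

\begin{proof}
Proposition \ref{corr} and \eqref{loc} give
\begin{equation}\label{var}
E[Y^N_t(G)^2]\le CN^{-d}\sum_xG(x/N)^2\;.
\end{equation}
Together with Proposition \ref{le}(a), this proves the first claim. The $\varphi_n$ are uniformly bounded, so $E\|Y^N_t\|^2_{-k'}\le C$ for every $k'>d/2$. Hence $Y^N_t$ is tight in $\mc H_{-k}$, and it suffices to consider the test functions $\varphi_n$.

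For $\varphi\in\mc S$, let $M^N_t(\varphi)$ be the Dynkin martingale of $(R_N\varphi)(z(tN^2))$. We claim that its predictable bracket satisfies
\begin{equation}\label{qv}
\int_0^tN^2\Gamma(R_N\varphi)(z(sN^2))\,ds\to2\kappa\int_0^tds\int T(s,u)^2|\nabla\varphi|^2du\quad\text{in }L^1\;.
\end{equation}
Take $R'_N$ from Proposition \ref{test}(b). Since $\Gamma^{1/2}$ is a seminorm and $E_s[\Gamma]\le C\mc D$, replacing $R_N\varphi$ by $R'_N$ costs $O(\sqrt\varepsilon)+o(1)$ in $L^1$. The thermostat part of $N^2\Gamma(R'_N)$ vanishes in the limit, because $K_s\le T^*\Keq$. The flip part is $\gamma N^{-d}\sum_xF_x^2$, where $F_x=N^{1+d/2}\delta_xR'_N$ is localized and $\Eeq[F_x]=0$. By Proposition \ref{le}(b), it may be replaced by $\gamma N^2\sum_xT(s,x/N)^2\|\delta_xR'_N\|^2$. Going back to $R_N\varphi$, using Proposition \ref{test}(c) and letting $\varepsilon\to0$, we obtain \eqref{qv}. Polarization gives the limits of the mixed brackets.

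Gaussian moment bounds give $N^2\sum_xE_s[(\delta_xR'_N)^4]\le CN^{-2-d}$. Moreover
\[
(a+b)^2\mathbf 1\{|a+b|>2\eta\}\le4a^4/\eta^2+4b^2\;.
\]
We apply this with $a=\delta_xR'_N$ and $b=\delta_x(R_N\varphi-R'_N)$, and let $\varepsilon\to0$. It follows that the jumps of $M^N(\varphi)$ satisfy Lindeberg's condition.

Square integrable vector martingales which satisfy Lindeberg's condition, and whose predictable brackets converge in probability to a continuous deterministic function, converge to the continuous Gaussian martingale with that bracket \cite[Theorem VIII.3.22]{JS}. Thus the $M^N(\varphi_n)$ converge jointly. Both hypotheses survive a bounded change of density of the initial law, so the limit is independent of $Y_0$.

Finally, let $Z_t=(R_N\varphi_n)(z(tN^2))-E_t[R_N\varphi_n]$. By Propositions \ref{test}(a) and \ref{corr}, $Z_t-Y^N_t(\varphi_n)\to0$ and the drift of $Z_t$ is $-\kappa\rho_nZ_t+o(1)$. Both statements hold in $L^2$, uniformly in $t$. Therefore, in $L^2$,
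\begin{equation}\label{duh}
Y^N_t(\varphi_n)=e^{-\kappa\rho_nt}Y^N_0(\varphi_n)+\int_0^te^{-\kappa\rho_n(t-s)}dM^N_s(\varphi_n)+o(1)\;.
\end{equation}
After an integration by parts we may pass to the limit, and this gives \eqref{ou}.
\end{proof}

For the flip dynamics, the hydrodynamic limit of the homogeneous unpinned chain is due to Simon \cite{Si}. For disordered chains with conservative noise, Green--Kubo bounds were obtained in \cite{B,BH} and equilibrium fluctuations in \cite{ES}. For lattice gases, nonequilibrium fluctuations were derived by entropy methods in dimension $d\le3$ in \cite{JM,LS}. The bound \eqref{var} is what allows every dimension here.

\begin{proof}[Proof of Theorem \ref{main}]
The stationary measures are admissible and have profile $\bar T$. Let $Y_0$ be a limit point of the tight sequence $Y^N_0$. By stationarity and \eqref{ou}, $Y_0$ has the law of $Y_0\circ S_t+W_t$ for every $t$. As $t\to\infty$, $Y_0(S_t\varphi_n)\to0$. Hence $Y_0$ is centered Gaussian, with
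\begin{equation}\label{lim}
E[Y_0(\varphi_n)Y_0(\varphi_l)]=\frac2{\rho_n+\rho_l}\int\bar T^2\,\nabla\varphi_n\cdot\nabla\varphi_l\,du\;.
\end{equation}
We have $2\nabla\varphi_n\cdot\nabla\varphi_l=\Delta(\varphi_n\varphi_l)+(\rho_n+\rho_l)\varphi_n\varphi_l$, and the Laplacian of $\bar T^2$ is $2(T_R-T_L)^2$. Green's formula produces no boundary term here. So \eqref{lim} equals $\mc C(\varphi_n,\varphi_l)$. This identifies the limit, and \eqref{ou} gives the time correlations.

Now multiply the identities \eqref{duh} for $n$ and $l$ and take expectations. By stationarity and \eqref{qv}, $\Ess[Y_0^N(\varphi_n)Y_0^N(\varphi_l)]$ converges to \eqref{lim}. The bound \eqref{var} and the density of $\mc S$ in $L^2$ extend this to continuous test functions.
\end{proof}

\section{Discrete heat equation with random conductances}\label{sec4}

In this section we express the evolution of quadratic forms through an electrical network on $\Lambda_N$. Let $g_x=2\gamma+\lambda_x$. Since $\delta_xF=-2p_x\partial_{p_x}F+2(F,p_x^2)p_x^2$, we have
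\begin{equation}\label{split}
\mc LF=\mc L_0F+2\gamma\sum_x(F,p_x^2)\,p_x^2\;,\qquad\mc L_0=A-\sum_xg_xp_x\partial_{p_x}\;.
\end{equation}
The operator $\mc L_0$ generates the damped linear flow $U_r$ given by $\dot q=p$, $\dot p=-\Phi q-gp$.

For small $\varepsilon$, $H+\varepsilon q\cdot p$ is a strict Lyapunov function, so $\|U_r\|\le Ce^{-cr}$. The exponential series bounds the $2\times2$ blocks of $U_r$ by $|U_r(x,y)|\le e^{Cr-|x-y|}$. A geometric mean of the two bounds gives
\begin{equation}\label{decay}
|U_r(x,y)|\le Ce^{-cr-c|x-y|}\;.
\end{equation}
In particular, $\mc L_0^{-1}F=-\int_0^\infty F\circ U_r\,dr$ is uniformly bounded on $\mc Q_N$.

Let $\zeta^x(r)$ be the damped trajectory started with $p_x=1$ and all other coordinates zero. Let $\pi_{xy}(r)$ be its momentum at $y$. The matrix $\pi$ is symmetric, since its Laplace transform is $s(s^2+sg+\Phi)^{-1}$. Define
\[
a_{xy}=2g_xg_y\int_0^\infty\pi_{xy}(r)^2dr\;,\qquad\beta_x=\frac{\lambda_xg_x}{2\gamma}\;,\qquad Q_y=-g_y\,\mc L_0^{-1}p_y^2\;.
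\]
Along the damped flow, $\dot H=-\sum_yg_yp_y^2$. Hence
\[
\sum_ya_{xy}=g_x\;,\qquad\sum_yQ_y=H\;.
\]
By \eqref{decay}, $(Q_y)$ is localized and $a_{xy}\le Ce^{-c|x-y|}$. For neighbors, $\pi_{xy}(r)=-\Phi_{xy}r^2/2+O(r^3)$, so $a_{xy}\ge c$. Set
\begin{gather*}
(\Delta_au)_x=\sum_ya_{xy}(u_y-u_x)-\beta_xu_x\;,\\
\mc E_0(u)=\frac12\sum_{x,y}a_{xy}(u_x-u_y)^2\;,\qquad\mc E(u)=\mc E_0(u)+\sum_x\beta_xu_x^2\;.
\end{gather*}
By \eqref{paths}, $\mc E_0(u)$ is comparable to $|\nabla u|^2$.

\begin{lemma}\label{network}
For every $u:\Lambda_N\to\bb R$,
\begin{equation}\label{LQ}
\mc LQ[u]=\sum_x\frac{2\gamma}{g_x}(\Delta_au)_x\,p_x^2\;,\qquad\mc D(Q[u])=\mc E(u)-\sum_x\frac{2\gamma}{g_x^2}(\Delta_au)_x^2\;.
\end{equation}
Let $w_x=(2\gamma\Ess[p_x^2]+\lambda_xT_x)/g_x$. Then, for $F\in\mc Q_N$,
\begin{equation}\label{mean}
\Ess[F]=\sum_y2g_yw_y\int_0^\infty F(\zeta^y(r))\,dr\;.
\end{equation}
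The function $w$ minimizes $\mc E_0(v)+\sum_x\beta_x(v_x-T_x)^2$, and the minimum is $(T_L-T_R)J_N$.
\end{lemma}

\begin{proof}
Since $g_x+\beta_x=g_x^2/2\gamma$,
\[
(Q[u],p_x^2)=\frac1{g_x}\sum_ya_{xy}u_y=\frac{g_x}{2\gamma}u_x+\frac{(\Delta_au)_x}{g_x}\;.
\]
Inserting this in \eqref{split} gives the first identity in \eqref{LQ}. Pairing that identity with $Q[u]$ gives the second.

Formula \eqref{mean} is the relation $\Ess[L_N\mc L_0^{-1}F]=0$. For $F=p_x^2$ it reads $g_x\Ess[p_x^2]=\sum_ya_{xy}w_y$, that is,
\[
\sum_ya_{xy}(w_y-w_x)=\beta_x(w_x-T_x)\;.
\]
This is the Euler equation of the minimization problem. Multiplying it by $w_x$ and summing, we find that the minimum is $\sum_x\beta_x(T_x-w_x)T_x$. To conclude, note that $\beta_x(T_x-w_x)=\lambda_x(T_x-\Ess[p_x^2])$ and that these terms sum to zero.
\end{proof}

We now homogenize the network. The argument is classical \cite{Ko,Ku}. We include it because the conductances have infinite range and depend on $N$.

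Define $a^\infty_{xy}$ and $Q^\infty_y$ by the same formulas on $\bb Z^d$, without thermostats. They are stationary and covariant under lattice symmetries. By Duhamel's formula and \eqref{decay}, they differ from $a_{xy}$ and $Q_y$ by terms which are exponentially small in the distance to the boundary of $\Lambda_N$. The same holds for the entries of $\Phi^{-1}$. Let
\begin{equation}\label{kappa}
\kappa=\inf_\chi\;\frac12\,\mathbf E\sum_ya^\infty_{0y}\,(y_1+\chi\circ\tau_y-\chi)^2\;,
\end{equation}
where the infimum is over bounded functions of $\omega$. Jensen's inequality on the bonds $\pm(1,0,\dots,0)$ gives $\kappa>0$.

Let $(\chi_i^j)_{j\ge1}$ be a minimizing sequence for the same problem with $y_i$ in place of $y_1$, and put $\psi^j_i(y)=y_i+\chi^j_i\circ\tau_y-\chi^j_i$. By the parallelogram law, $\psi_i^j(y)$ converges in $L^2$ for $|y|=1$. Summing along paths, it converges for all $y$ to a limit $\psi_i(y)$, with error $o(1)|y|$ in $L^2$. The limit is antisymmetric under reversal of the bond. The Euler equation and the lattice symmetries give
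\begin{equation}\label{cell}
\sum_ya^\infty_{0y}\psi_i(y)=0\;,\qquad\frac12\mathbf E\sum_ya^\infty_{0y}\psi_i(y)\psi_l(y)=\frac12\mathbf E\sum_ya^\infty_{0y}\psi_i(y)\,y_l=\kappa\,\mathbf 1_{\{i=l\}}\;.
\end{equation}
For smooth $G$, let
\[
G^j_N(x)=G(x/N)+N^{-1}\sum_i\partial_iG(x/N)\,\chi^j_i(\tau_x\omega)\;.
\]
Then
\begin{equation}\label{incr}
N\{G^j_N(y)-G^j_N(x)\}=\sum_i\partial_iG(x/N)\,\psi^j_i(y-x)\circ\tau_x+O(|x-y|^2/N)\;.
\end{equation}
Functions on $\Lambda_N$ are identified with step functions on $[0,1]^d$.

\begin{lemma}\label{hom}
For almost every $\omega$ the following hold.
\begin{enumerate}
\item[(a)] For smooth $G$, $\ \lim_j\lim_NN^{2-d}\mc E_0(G^j_N)=\kappa\int|\nabla G|^2du$.
\item[(b)] If $v_N\to v$ in $L^2$ with $v\in H^1$, then $\liminf_NN^{2-d}\mc E_0(v_N)\ge\kappa\int|\nabla v|^2du$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{incr}, \eqref{cell} and the ergodic theorem.

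For (b), let $X$ be a smooth vector field with compact support in the open cube. Extend $v_N$ by zero to $\bb Z^d$, and set
\[
I_N=\frac{N^{1-d}}2\sum_{x,y,i}a^\infty_{xy}\,\psi_i(y-x)\circ\tau_x\;\frac{X_i(x/N)+X_i(y/N)}2\,\{v_N(y)-v_N(x)\}\;.
\]
By antisymmetry and the first identity in \eqref{cell},
\[
I_N=-\frac{N^{1-d}}2\sum_xv_N(x)\sum_{y,i}a^\infty_{xy}\,\psi_i(y-x)\circ\tau_x\,\{X_i(y/N)-X_i(x/N)\}\;.
\]
Rescaled square integrable stationary fields converge weakly in $L^2$ to their means. Hence $I_N\to-\kappa\int v\operatorname{div}X\,du$.

On the other hand, only pairs with an endpoint in $N\operatorname{supp}X$ contribute to $I_N$. For these pairs $a^\infty$ may be replaced by $a$ at an exponentially small cost. So Schwarz's inequality and the ergodic theorem give
\[
I_N^2\le\big\{N^{2-d}\mc E_0(v_N)+o(1)\big\}\Big\{\kappa\int|X|^2du+o(1)\Big\}\;.
\]
It remains to optimize over $X$.
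\end{proof}

Suppose that $N^{2-d}\{\mc E_0(v_N)+\sum_x\beta_x(v_N(x)-T_x)^2\}$ is bounded. By the discrete Poincar\'e, Rellich and trace theorems, $v_N$ is precompact in $L^2$, and its limit points lie in $H^1$ and have traces $T_L,T_R$ on the two faces. Conversely, smooth functions equal to $T_L$ and $T_R$ near these faces are dense in that class, and for them $G_N^j$ has no boundary energy when $N$ is large. Lemma \ref{hom} thus implies the convergence of minima and minimizers. By Lemma \ref{network},
\begin{equation}\label{w}
w\to\bar T\ \text{ in }L^2\;,\qquad|\nabla w|^2\le CN^{d-2}\;,\qquad N^{2-d}J_N\to\kappa(T_L-T_R)\;.
\end{equation}
Since $w_x=\Ess[p_x^2]$ off the two faces, and $\Ess[p_x^2]\le T^*$, this proves Theorem \ref{fourier}.

\begin{proof}[Proof of Proposition \ref{test}]
Let $f=-\kappa\Delta\varphi$, and let $u_N$ solve $-N^2\Delta_au_N=(g/2\gamma)f$. It minimizes
\[
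N^{2-d}\mc E(v)-2N^{-d}\sum_x(g_x/2\gamma)f(x/N)v_x\;.
\]
The value at $v$ exceeds the minimum by exactly $N^{2-d}\mc E(v-u_N)$, and the minimum equals $-N^{2-d}\mc E(u_N)$. The argument above, with zero boundary values, gives $u_N\to\varphi$ in $L^2$ and $N^{2-d}\mc E(u_N)\to\kappa\int|\nabla\varphi|^2$. For smooth $G$ vanishing near the two faces, it also gives
\begin{equation}\label{approx}
\lim_j\lim_NN^{2-d}\mc E(u_N-G^j_N)=\kappa\int|\nabla(\varphi-G)|^2du\;.
\end{equation}

Introduce the localized families
\[
\hat e_x=\tfrac12\big\{p_x^2+q_x(\Phi q)_x\big\}\;,\qquad V_x=\tfrac12q_xp_x+\tfrac14g_xq_x^2\;.
\]
They satisfy $\sum_x\hat e_x=H$, $\Eeq[\hat e_x]=1$, and the virial identity $\mc LV_x=p_x^2-\hat e_x$. Define
\[
R_N\varphi=N^{-d/2}\big\{Q[u_N]+N^{-2}V[f]\big\}\;.
\]
By \eqref{LQ}, $N^2\mc LR_N\varphi=-N^{-d/2}\hat e[f]$. The families $e$, $\hat e$ and $Q$ all sum to $H$, so (a) follows from \eqref{loc}.

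For (b), take $R'_N=N^{-d/2}Q[G^j_N]$. The term with $V$ contributes $O(N^{-2})$ to $N^2\mc D$. Since $\mc D(Q[u])\le\mc E(u)$, \eqref{approx} gives the required approximation when $G$ is close to $\varphi$ in $H^1$ and $j$ is large. Because $\delta_xH=0$,
\begin{equation}\label{dR}
N^{1+d/2}\delta_xR'_N=\sum_yN\{G^j_N(y)-G^j_N(x)\}\,\delta_xQ_y\;,
\end{equation}
and this family is localized by \eqref{incr}. The thermostat term is exponentially small in $N$, since $G^j_N$ vanishes within a distance of order $N$ from the two faces.

For (c), formulas \eqref{dR}, \eqref{incr} and the ergodic theorem give
\[
\frac\gamma2N^2\sum_xh(x/N)\|\delta_xR'_N\|^2\to\int h\,\nabla G\cdot b^j\,\nabla G\,du\;,
\]
where, with the scalar product of the infinite crystal,
\[
b^j_{il}=\frac\gamma2\,\mathbf E\Big(\sum_y\psi^j_i(y)\,\delta_0Q^\infty_y\,,\,\sum_y\psi^j_l(y)\,\delta_0Q^\infty_y\Big)\;.
\]
As $j\to\infty$, $b^j$ converges to the matrix defined in the same way from $\psi$. That matrix commutes with the lattice symmetries, so it equals $\kappa'I$ for some $\kappa'$. Letting $G\to\varphi$ proves (c) with $\kappa'$ in place of $\kappa$.

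By (b), the thermostat part of $N^2\mc D(R_N\varphi)$ tends to zero. Taking $h=1$ therefore gives $N^2\mc D(R_N\varphi)\to\kappa'\int|\nabla\varphi|^2$. On the other hand $|\Delta_au_N|^2\le CN^{d-4}$, so by \eqref{LQ} the same limit is $\lim_NN^{2-d}\mc E(u_N)=\kappa\int|\nabla\varphi|^2$. Hence $\kappa'=\kappa$.
\end{proof}

We close this section with the local behavior of the means. Define $\xi_x(t)\in\mc Q_N$ by $(\xi_x(t),F)=E_t[\delta_xF]$ for all $F\in\mc Q_N$. This is the microscopic counterpart of the temperature gradient.

\begin{lemma}\label{means}
The stationary measures have profile $\bar T$, and Proposition \ref{le}(a) holds. Under its hypotheses, for every localized family,
\begin{gather}
\int_0^tN^{-d}\sum_x\big|E_s[F_x]-T(s,x/N)\Eeq[F_x]\big|^2ds\to0\;,\label{m1}\\
\int_0^t\sum_x\|\xi_x(s)\|^2ds\le C(1+t)N^{d-2}\;.\label{m2}
\end{gather}
\end{lemma}

\begin{proof}
We start with the stationary case. Formula \eqref{mean} with $w\equiv1$ represents $\Eeq$. By \eqref{decay}, therefore,
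\[
\big|\Ess[F_x]-w_x\Eeq[F_x]\big|\le C\sum_ye^{-c|x-y|}|w_y-w_x|\;.
\]
For any $F\in\mc Q_N$ we have $\delta_xF=p_x\ell$, where $\ell$ is a linear form not involving $p_x$ and $\Eeq[\ell^2]=\|\delta_xF\|^2\le4\|F\|^2$. So $\Eeq[\delta_xF]=0$ and $|(\delta_xF)(\zeta^y(r))|\le Ce^{-cr-c|x-y|}\|F\|$. Hence the same right hand side bounds $\|\xi_x\|$. Now \eqref{m1} and \eqref{m2} follow from \eqref{w} and \eqref{paths}. The choice $F_x=\hat e_x$ shows that the profile is $\bar T$, because $\|e[G]-\hat e[G]\|=o(N^{d/2})$ for continuous $G$.

In general,
\[
(E_s-\Ess)[F]=(E_0-\Ess)[e^{sN^2\mc L}F]\;,\qquad|(E_s-\Ess)[F]|\le CN^{d/2}\|F\|\;.
\]
Apply this to $F=R_N\varphi_n$. By Proposition \ref{test}(a) and the contractivity of $e^{sN^2\mc L}$, we get Proposition \ref{le}(a) for $G=\varphi_n$. It extends to continuous $G$ by density.

Let $P=\prod_x\sigma_x$, so that $\mc L^*=P\mc LP$. Write $(E_s-\Ess)[F]=(Pn_s,F)$. Then $n_s=e^{sN^2\mc L}n_0$ and $\|n_0\|^2\le CN^d$. Set $D_s=\mc D(n_s)+\mc D(\mc Ln_s)$. Both $n_s$ and $\mc Ln_s$ solve $\partial_sn=N^2\mc Ln$, so
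\begin{equation}\label{Ds}
\int_0^\infty D_s\,ds\le CN^{d-2}\;.
\end{equation}
As $\xi_x(s)$ differs from its stationary value by $\delta_xPn_s$, this proves \eqref{m2}.

The part of a form $F$ which is odd in $p$ has squared norm at most $\mc D(F)/2\gamma$. Also $\|(\mc L-A)F\|^2\le C\mc D(F)$, since $\mc L-A$ is bounded, symmetric and nonpositive. The operator $A$ exchanges even and odd forms. So the even part of $\mc Ln_s$ is controlled by $\mc D(n_s)$, and its odd part by $\mc D(\mc Ln_s)$. Thus $\|\mc Ln_s\|^2\le CD_s$.

Put $v_s(x)=2\gamma(n_s,p_x^2)/g_x$. By \eqref{split}, $n_s-Q[v_s]=\mc L_0^{-1}\mc Ln_s$. Hence $\|n_s-Q[v_s]\|^2$, $\|\mc LQ[v_s]\|^2$ and $\mc D(Q[v_s])$ are all bounded by $CD_s$. The two identities in \eqref{LQ} then give
\[
|\nabla v_s|^2\le C\mc E(v_s)\le CD_s\;.
\]
Now write
\[
(PQ[v_s],F_x)=v_s(x)\Eeq[F_x]+\sum_y\{v_s(y)-v_s(x)\}(PQ_y,F_x)\;.
\]
By \eqref{paths} and the dual form of \eqref{loc},
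\begin{equation}\label{vs}
\sum_x\big|(E_s-\Ess)[F_x]-v_s(x)\Eeq[F_x]\big|^2\le CD_s\;.
\end{equation}

Take $F_x=\hat e_x$ in \eqref{vs} and use Proposition \ref{le}(a). We find that the average of $v_s$ over any fixed macroscopic cube converges, in $L^2(ds)$, to that of $T(s)-\bar T$. Poincar\'e's inequality on small cubes and \eqref{Ds} improve this to convergence in $L^2([0,t]\times[0,1]^d)$. Together with \eqref{vs} and the stationary case, this proves \eqref{m1}.
\end{proof}

\section{Correlation estimates}\label{sec5}

We prove here Proposition \ref{corr} and Proposition \ref{le}(b). The first proof uses nothing from Section \ref{sec4}.

\begin{proof}[Proof of Proposition \ref{corr}]
Between flips, $K_t$ solves a linear Lyapunov equation whose source is diagonal, with entries $2N^2\lambda_xT_x$ at the momenta. At a flip, $K_t$ is conjugated by the corresponding reflection. If all $T_x$ equal $T^*$, then $T^*\Keq$ is a constant solution. So $T^*\Keq-K_t$ solves the same equation with a nonnegative source, and it remains nonnegative.

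The generator of $K_t$ acts on $\<F\>_K$ as $N^2L_N$ acts on $F$. Let $F_s=e^{sN^2\mc L}F$. Up to a deterministic function, $s\mapsto\<F_{t-s}\>_{K_s}$ is a pure jump martingale. Therefore
\begin{equation}\label{green}
\Var\<F\>_{K_t}=\Var\<F_t\>_{K_0}+\gamma N^2\int_0^t\sum_xE\big[\<\delta_xF_{t-s}\>_{K_s}^2\big]\,ds\;.
\end{equation}
Write $\delta_xF=p_x\ell$ with $\Eeq[\ell^2]=\|\delta_xF\|^2$. Schwarz's inequality gives $|\<\delta_xF\>_{K_s}|\le T^*\|\delta_xF\|$. So the last term in \eqref{green} is at most
\[
2(T^*)^2N^2\int_0^t\mc D(F_s)\,ds=(T^*)^2\big\{\|F\|^2-\|F_t\|^2\big\}\;.
\]
This replaces the bound of \cite{LMO} on the time spent on the diagonal. It shows that \eqref{adm} is preserved.

If $F=z\cdot Mz$, its variance given $K_t$ is $2\Tr(MK_tMK_t)\le(T^*)^2\|F\|^2$. This gives the first bound of the proposition. The second follows from $\<p_x^2\ell^2\>_{K_t}\le3(T^*)^2\Eeq[\ell^2]$. The third follows from $|\Tr(MK_t)|\le CN^{d/2}\|F\|$.

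It remains to construct the stationary measure. We claim that all eigenvalues of $\mc L$ have negative real part. Otherwise, the real and imaginary parts of some eigenfunction $F$ have zero Dirichlet form. Then
\[
F=\tfrac12q\cdot Mq+\tfrac12\sum_xv_xp_x^2\;,
\]
with $M$ symmetric and $v=0$ on the two faces. The form $\mc LF=p\cdot(M-v\Phi)q$ is odd in $p$, while $F$ is even. So it vanishes, and $v\Phi=M$ is symmetric. This forces $v$ to be constant, and hence $F=0$, a contradiction.

Consequently the random linear flow with flips and friction, but without Brownian forcing, tends to zero exponentially in mean square. Start the process from $z=0$ at time $-t$ and let $t\to\infty$. The solution converges to a stationary one, and any other solution driven by the same noise merges with it. This gives existence and uniqueness. The conditional covariances increase to their limit, so \eqref{adm} passes to the limit.
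\end{proof}

Define a symmetric operator $\Psi_s$ on $\mc Q_N$ by
\[
(F,\Psi_sF')=\Cov\big(\<F\>_{K_s},\<F'\>_{K_s}\big)\;.
\]
By \eqref{adm}, $0\le\Psi_s\le(T^*)^2$. Applying the generator of $K_s$ to a product of two linear functionals, we obtain the closed equation
\begin{equation}\label{psi}
N^{-2}\partial_s\Psi_s=B^*\Psi_s+\Psi_sB+\gamma\sum_x(\sigma_x\Psi_s\sigma_x-\Psi_s)+\gamma\sum_x\xi_x(s)\otimes\xi_x(s)\;.
\end{equation}
As for the exclusion process, the source is the square of the gradient of the profile, concentrated near the diagonal.

\begin{lemma}\label{conc}
Under the hypotheses of Proposition \ref{le}, for every localized family,
\[
\int_0^tN^{-d}\sum_x\Var\<F_x\>_{K_s}\,ds\to0\;.
\]
\end{lemma}

\begin{proof}
By \eqref{adm} and truncation, we may assume that $F_x$ is a monomial in variables within a fixed distance of $x$.

The functional $F\mapsto\<F\>_{K_0}$ has norm at most $CN^{d/2}$. Hence $\Tr\Psi_0\le CN^d$, and so $\|\Psi_0\|_{\rm HS}^2\le CN^d$. Take the trace of \eqref{psi} against $\Psi_s$. Since $B+B^*\le0$,
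\[
N^{-2}\partial_s\|\Psi_s\|_{\rm HS}^2+\gamma\sum_x\|\sigma_x\Psi_s\sigma_x-\Psi_s\|_{\rm HS}^2\le2\gamma(T^*)^2\sum_x\|\xi_x(s)\|^2\;.
\]
Set
\[
r_x=\int_0^t\big\{\|\sigma_x\Psi_s\sigma_x-\Psi_s\|_{\rm HS}^2+\|\xi_x(s)\|^2\big\}\,ds\;.
\]
By \eqref{m2}, $\sum_xr_x\le CN^{d-2}$. Call $x$ good if its distance to the boundary of $\Lambda_N$ exceeds $\log N$, and $r_y\le1/N$ whenever $|y-x|\le\log N$. All but $o(N^d)$ sites are good. It therefore suffices to prove that $\int_0^t(F_{x},\Psi_sF_{x})\,ds\to0$ along every sequence of good sites $x=x_N$.

Translate $x_N$ to the origin. Pass to a subsequence along which the entries of $\Phi$ converge, and $\int_0^t(F,\Psi_sF')\,ds$ converges for all quadratic monomials $F,F'$. The limit $\Phi$ is a matrix on $\bb Z^d$ satisfying the same bounds as before. The second limit defines a nonnegative bilinear form $\Psi$ on quadratic forms in finitely many variables. We must show that $\Psi=0$. It has the following properties.
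\begin{enumerate}
\item[(i)] $\Psi$ is continuous for the $\ell^2$ norm of the coefficients.
\item[(ii)] $\sum_y\Psi(p_xp_y,p_xp_y)\le t\,(T^*)^2$ for every $x$.
\item[(iii)] $\Psi(\sigma_xF,\sigma_xF')=\Psi(F,F')$ for every $x$.
\item[(iv)] $\Psi(AF,F')+\Psi(F,AF')=0$.
\end{enumerate}
Property (i) comes from \eqref{adm}. Property (ii) holds because the momentum block of $K_s$ has norm at most $T^*$, so its rows have $\ell^2$ norm at most $T^*$. Property (iii) holds because $x_N$ is good. For (iv), integrate \eqref{psi} in time and test it on $F,F'$. Only finitely many terms of the two sums contribute, and each tends to zero, as does the left hand side.

The derivations which satisfy (iv) in place of $A$ form a Lie algebra. By (iii) it contains $A_x=\frac12(A-\sigma_xA\sigma_x)$. For neighbors $x,y$ it then contains
\[
[A_x,A_y]=\Phi_{xy}\,(p_y\partial_{p_x}-p_x\partial_{p_y})\;,
\]
where $\Phi_{xy}\neq0$. So $\Psi$ is invariant under rotations of two neighboring momenta. Its null space $\mc N$ is a vector space, stable under all these derivations.

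Fix $x$. By rotation invariance, $\Psi(p_xp_y,p_xp_y)$ is constant as $y$ runs through a connected component of $\bb Z^d\setminus\{x\}$. The components are infinite, so (ii) gives $p_xp_y\in\mc N$ for $y\ne x$. Applying the commutator to $p_xp_y$, we get $p_x^2-p_y^2\in\mc N$ for neighbors, and hence for all $x,y$. Thus, modulo $\mc N$, the form $p_x^2$ equals the average of $p_y^2$ over any $n$ sites. By (i), $\Psi(p_x^2,p_x^2)\le C/n$, so $p_x^2\in\mc N$.

Let $f_x=(\Phi q)_x$. We have
\[
A_x(p_xp_y)=-(1+\mathbf 1_{\{x=y\}})f_xp_y\;,\qquad A_y(f_xp_y)=\Phi_{xy}p_y^2-f_xf_y\;.
\]
Hence $f_xp_y$ and $f_xf_y$ belong to $\mc N$. Since $\Phi$ is invertible on $\ell^2(\bb Z^d)$, the products $p_xp_y$, $f_xp_y$ and $f_xf_y$ span a dense subspace. By (i), $\Psi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{le}(b)]
By Gaussian moment bounds and truncation, we may assume that $F_x$ depends only on sites within a fixed distance of $x$. Given $K_s$, the configuration is Gaussian with covariance bounded by $C$ times the identity. The Gaussian Poincar\'e inequality then bounds the conditional variance of $N^{-d}\sum_xF_x^2$ by $CN^{-d}$. So we may replace $F_x^2$ by $\<F_x^2\>_{K_s}$.

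By Wick's formula, $\<F_x^2\>_{K_s}$ is a homogeneous quadratic polynomial, with bounded coefficients, in the entries of $K_s$ near $x$. These entries are bounded. By Lemma \ref{conc} and \eqref{m1}, they may be replaced by those of $T(s,x/N)\Keq$, with an error whose mean square vanishes on average over $x$ and $s$. The resulting expression is $T(s,x/N)^2\Eeq[F_x^2]$, which concludes the proof.
\end{proof}

\end{document}
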